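# Regular homomorphisms preserve splinters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that splinters and derived splinters ascend along every regular homomorphism of Noetherian rings. This settles the strengthening of the direct summand theorem proposed by Datta and Tucker, which was open in mixed characteristic. We deduce it from a statement about an arbitrary base: modulo any integer, every proper cover of the target is cohomologically dominated by a cover pulled back from the base. As a by-product, we obtain a proof of the direct summand theorem that uses neither perfectoid rings nor almost mathematics.

## 1. Introduction

A *cover* is a proper surjective morphism. A cover of a ring means a cover of its spectrum. A Noetherian ring $A$ is a *derived splinter* if $A\to R\Gamma(X,\mathcal O_X)$ splits in $D(A)$ for every cover $X$ of $A$. It is a *splinter* if this holds for every finite cover. A ring map is *regular* if it is flat with geometrically regular fibres.

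Datta and Tucker [DT, §§1 and 4] asked whether regular homomorphisms preserve splinters. They observed that a positive answer would imply Hochster's direct summand conjecture.

### Previous results

For a regular map $A\to B$, the answer was known to be positive in the following cases.

- $A$ is a regular ring. This is the direct summand theorem, due to Hochster in equal characteristic and to André [An] in general. Bhatt [B3] proved the derived version.
- The map is essentially étale, a henselization, or the completion of a local ring with geometrically regular formal fibres [DT].
- $A$ contains a field [L1, Theorem 1.1].
- The map is local and $\mathfrak m_AB=\mathfrak m_B$ [L1, Theorem 1.3].

In mixed characteristic, the question was open even for $A\to A[x]$ with $A$ complete local; see the final remark of [L1].

There are two neighbouring results. Smooth pullback is known for *perturbed* test ideals of log $\mathbb Q$-Gorenstein pairs of finite type over a discrete valuation ring [BMP+, Theorem B]. Diembeck [Di] recently proved regular ascent for *birational* derived splinters, answering a question of Lyu [L2]. That argument uses that the covers have degree one. The difficulty for splinters lies in covers whose degree is divisible by the residue characteristic.

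### New results

**Theorem A.** *Let $A\to B$ be a regular homomorphism of Noetherian rings.*

1. *If $A$ is a splinter, then so is $B$.*
2. *If $A$ is a derived splinter, then so is $B$.*

There is no assumption on the characteristic, and no excellence or $\mathbb Q$-Gorenstein hypothesis. The main step makes no assumption on the singularities of $A$. Write $X_B=X\times_A\operatorname{Spec}B$.

**Theorem B.** *Let $A\to B$ be a regular homomorphism of Noetherian rings, and let $\Lambda$ be $\mathbb Q$ or $\mathbb Z/N$ with $N\ge2$. For every cover $Y$ of $B$, there are a cover $X$ of $A$ and a morphism*
$$R\Gamma(Y,\mathcal O_Y)\longrightarrow R\Gamma(X_B,\mathcal O_{X_B})\otimes^L_{\mathbb Z}\Lambda$$
*in $D(B)$ that sends $1$ to $1$.*

Theorem B also has consequences for rings that are not splinters. For a cover $X$ of $A$, put
$$\mathfrak t(X/A)=\operatorname{im}\Big(\operatorname{Hom}_{D(A)}(R\Gamma(X,\mathcal O_X),A)\xrightarrow{\ \mathrm{ev}_1\ }A\Big),\qquad \mathfrak t(A)=\bigcap_X\mathfrak t(X/A).$$
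Thus $A$ is a derived splinter exactly when $\mathfrak t(A)=A$. For a normal Gorenstein domain, $\mathfrak t(A)$ is the unperturbed alteration test ideal of [BMP+].

**Theorem C.** *If $A\to B$ is a regular homomorphism of Noetherian rings, then $\mathfrak t(A)B\subseteq\mathfrak t(B)$. Equality holds if $B$ is a polynomial ring over $A$, or if the map is local and $A$ is complete.*

For a domain $A$, let $A^+$ be its integral closure in an algebraic closure of its fraction field. The plus closure of an ideal $I$ is $I^+=IA^+\cap A$.

**Theorem D.** *Let $A\to B$ be a regular homomorphism of Noetherian domains. If an ideal $J\subseteq B$ contains the image of a positive integer, then*
$$J^+=J\,(A^+\otimes_AB)\cap B.$$
*In particular, $(IB)^+=I^+B$ for every ideal $I\subseteq A$ containing the image of a positive integer.*

In characteristic $p$, the condition on the ideals is automatic. To my knowledge, Theorem B and the formula for $J^+$ are new in that case as well.

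### Method and credit

The framework comes from Lyu's paper [L2]. There, étale ascent is proved by dominating a modification of $B$ by the pullback of a modification of $A$ [L2, Theorem 5.1]. Derived splittings are carried through non-flat direct limits by approximation with perfect complexes [L2, Theorem 4.4]. We use both ideas, and the trace ideals of [L2, §2.4].

For arbitrary covers, domination by a morphism of schemes is impossible in positive relative dimension. For example, the cover $y^2=x$ of $k[x]$ is not dominated by any cover pulled back from $k$. We show that domination nevertheless holds on cohomology modulo $N$.

A cover of $\mathbb P^1_A$ is dominated by a semistable curve over an alteration of $A$. Choose points $P,Q$ of its generic fibre above $0,\infty$. Since the Jacobian is divisible, there is a function $f$ with $\operatorname{div}f\equiv P-Q \pmod N$. The form $df/f$ is automatically integral, and modulo $N$ it supplies the splitting.

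The use of semistable curves and divisibility in Jacobians is inspired by Bhatt [B2]. Reducing $df/f$ modulo $N$ is a classical device, used for instance in Coleman's construction of Hodge–Tate periods [Col].

## 2. Conventions and standard results

Write $R\Gamma(Y)=R\Gamma(Y,\mathcal O_Y)$ and $M_\Lambda=M\otimes^L_{\mathbb Z}\Lambda$, with $\Lambda$ as in Theorem B. An element $a\in\Lambda$ defines a morphism $a\colon M\to M_\Lambda$. A morphism is *unital* if it sends $1$ to $1$ on $H^0$. It need not be multiplicative.

**(F1) Finiteness.** Let $Y$ be a cover of a Noetherian ring $B$. Then $R\Gamma(Y)$ lies in $D^b_{\rm coh}(B)$ and commutes with flat base change. For $F\in D^b_{\rm coh}(B)$ and $M\in D^+(B)$, the module $\operatorname{Hom}_{D(B)}(F,M)$ commutes with flat base change [St, 0A6A]. It is finitely generated when $M=B$.

**(F2) Extending covers.** If $U$ is open in a Noetherian scheme $W$, every cover $Y\to U$ is the restriction of a cover $\overline Y\to W$. Indeed, take the schematic closure of $Y$ in a Nagata compactification over $W$ [St, 0F41], and add a disjoint copy of $(W\setminus U)_{\rm red}$.

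**(F3) Semistable modification** (de Jong [dJ], in the form of [Te, Theorem 1.5]). Let $S$ be an integral Noetherian scheme. Let $C\to S$ be flat and proper of pure relative dimension one. Let $D\subset C$ be a closed subscheme that is flat of relative dimension zero over $S$. Call $(C,D)$ *semistable* if the geometric fibres of $C$ are reduced with at worst nodes, and $D$ is étale over $S$ and lies in the smooth locus.

If the generic fibre of $(C,D)$ is semistable, then there are an alteration $S'\to S$, a semistable pair $(C',D')$ over $S'$, and a proper morphism $(C',D')\to(C,D)_{S'}$ that is an isomorphism on generic fibres.

**(F4) Duality** [Con]. A proper semistable curve $\pi\colon\mathcal C\to X$ over a Noetherian scheme has an invertible dualizing sheaf $\omega$, equal to $\Omega^1_{\mathcal C/X}$ on the smooth locus. There is a trace $R\pi_*\omega[1]\to\mathcal O_X$ compatible with base change. For a smooth curve over a field, the trace is given by the sum of residues, up to a universal sign which we normalize to $+1$.

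For $q\colon\mathbb P^1_X\to X$ and $F\in D^b_{\rm coh}(\mathbb P^1_X)$, duality says that $Rq_*$ induces a bijection
$$\operatorname{Hom}(F,\omega_\Lambda)\xrightarrow{\ \sim\ }\operatorname{Hom}(Rq_*F,Rq_*\omega_\Lambda).\tag{1}$$

**(F5) Structure of regular maps.** A regular homomorphism of Noetherian rings is a filtered colimit of smooth maps (Popescu; [St, 07GC]). A smooth algebra is, Zariski locally on its spectrum, standard étale over a polynomial ring [St, 054L, 00UE].

Section 6 uses one further result, which is stated there.

## 3. The projective line

The first lemma is a derived form of Abel's theorem.

**Lemma 3.1.** *Let $X$ be a normal integral Noetherian scheme. Let $\pi\colon\mathcal C\to X$ be a proper semistable curve whose generic fibre $C$ is smooth and geometrically connected. Let $s_1,\dots,s_r$ be disjoint sections in the smooth locus, with generic points $P_1,\dots,P_r$. Suppose that a rational function $f$ on $C$ has divisor $\sum m_iP_i$. Then*
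$$\sum_i m_i\,s_i^*=0\quad\text{in }\operatorname{Hom}_{D(X)}(R\pi_*\mathcal O_{\mathcal C},\mathcal O_X).$$

*Proof.* Put $D=\sum s_i(X)$. We first show that the relative differential $df/f$ is a global section of $\omega(D)$.

The scheme $\mathcal C$ is integral, since it is flat over $X$ with integral generic fibre. It satisfies $(S_2)$, since $X$ does and the fibres are Cohen–Macaulay. As $\omega(D)$ is invertible, it suffices to check regularity at each point $z\in\mathcal C$ of codimension one. By flatness, there are two cases.

- The point $z$ is a closed point of $C$. On $C$, the form $df/f$ has at most simple poles, all among the $P_i$.
- The point $z$ is a generic point of the fibre over a codimension-one point $\xi\in X$. The fibre is geometrically reduced, so $\pi$ is smooth at $z$, and a uniformizer $t$ of $\mathcal O_{X,\xi}$ is a uniformizer of $\mathcal O_{\mathcal C,z}$. Write $f=t^nu$ with $u$ a unit. The relative differential of $t$ is zero, so $df/f=du/u$ is regular at $z$.

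Thus $df/f$ defines a map $\mathcal O_{\mathcal C}(-D)\to\omega$. Pushing forward and applying the trace gives
$$\lambda\colon R\pi_*\mathcal O_{\mathcal C}(-D)[1]\to\mathcal O_X.$$
The sequence $0\to\mathcal O_{\mathcal C}(-D)\to\mathcal O_{\mathcal C}\to\mathcal O_D\to0$ gives a distinguished triangle
$$R\pi_*\mathcal O_{\mathcal C}\xrightarrow{(s_i^*)}\bigoplus_i\mathcal O_X\xrightarrow{(\partial_i)}R\pi_*\mathcal O_{\mathcal C}(-D)[1]\xrightarrow{+1}.\tag{2}$$
Each $\lambda\partial_i$ is an endomorphism of $\mathcal O_X$, that is, a function on $X$. It can therefore be computed at the generic point, where it equals $\operatorname{res}_{P_i}(df/f)=m_i$. Consecutive maps in (2) compose to zero, so
$$\sum_i m_is_i^*=\lambda\circ\sum_i\partial_is_i^*=0.\qquad\square$$

**Proposition 3.2.** *Let $A$ be a domain of finite type over $\mathbb Z$, and let $\overline Y\to\mathbb P^1_A$ be a cover. There are a cover $X$ of $A$, a proper $X$-scheme $\mathcal C$, and an $A$-morphism $\mathcal C\to\overline Y$ with the following property. If $g\colon\mathcal C\to\mathbb P:=\mathbb P^1_X$ is the induced map, then the canonical morphism $\mathcal O_{\mathbb P}\to(\mathcal O_{\mathbb P})_\Lambda$ factors through $\mathcal O_{\mathbb P}\to Rg_*\mathcal O_{\mathcal C}$.*

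*Proof.* **Step 1: the generic curve.** Let $K$ be the fraction field of $A$. Choose an integral curve in $\overline Y_{\overline K}$ that dominates $\mathbb P^1_{\overline K}$, and let $C$ be its normalization. Then $C$ is a smooth connected projective curve over $\overline K$ with a map to $\overline Y$. The coordinate $x$ of $\mathbb P^1$ is a nonconstant function on $C$.

Choose a rational function $f$ on $C$ and an element $c\in\Lambda$ as follows.

- If $\Lambda=\mathbb Q$, take $f=x$ and $c=1/\deg x$.
- If $\Lambda=\mathbb Z/N$, choose $P,Q\in C(\overline K)$ with $x(P)=0$ and $x(Q)=\infty$. Multiplication by $N$ on the Jacobian is an isogeny, in every characteristic. Hence there are a divisor $E$ and a function $f$ with $\operatorname{div}f=P-Q+NE$. Take $c=1$.

Write $\operatorname{div}f=\sum_{i=1}^r m_iP_i$ with the $P_i$ distinct, and put $a_i=cm_i\in\Lambda$. Let $\Sigma_0$ and $\Sigma_\infty$ be the sets of indices with $x(P_i)=0$ and $x(P_i)=\infty$, respectively. Put $\Sigma=\Sigma_0\sqcup\Sigma_\infty$. In both cases,
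$$a_i=0\ \text{ for }i\notin\Sigma,\qquad\sum_{i\in\Sigma_0}a_i=1.\tag{3}$$

**Step 2: a semistable model.** The curve $C$, its map to $\overline Y$, the function $f$ and the points $P_i$ descend to a finite extension $K_1$ of $K$. Let $A_1\subset K_1$ be a finite $A$-algebra with fraction field $K_1$. Embed the descended curve in some $\mathbb P^m_{K_1}$. Take the schematic closures of the curve and of $\{P_1,\dots,P_r\}$ in $\mathbb P^m_{A_1}\times_A\overline Y$.

By flattening [RG, I, Théorème 5.2.2], the strict transforms of both closures are flat over a suitable blow-up of $\operatorname{Spec}A_1$. Apply (F3), and then pull back to the normalization of the new base. This normalization is finite, since the base is of finite type over $\mathbb Z$.

We obtain a normal integral cover $X$ of $A$, a semistable pair $(\mathcal C,D)$ over $X$, and a map $\mathcal C\to\overline Y$, all extending the generic data. The scheme $D$ is finite étale over the normal scheme $X$ and is generically split. It is therefore a disjoint union of sections $s_i$ extending the $P_i$.

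Let $\pi\colon\mathcal C\to X$ and $q\colon\mathbb P\to X$ be the projections, so that $\pi=qg$. For $i\in\Sigma_0$, the map $gs_i$ is the section $0$ of $\mathbb P$, because this holds generically. Likewise, $gs_i=\infty$ for $i\in\Sigma_\infty$.

**Step 3: a functional on the base.** Compose the identity of Lemma 3.1 with $c\colon\mathcal O_X\to(\mathcal O_X)_\Lambda$. By (3), the morphism
$$\sum_{i\in\Sigma}a_is_i^*\colon R\pi_*\mathcal O_{\mathcal C}\to(\mathcal O_X)_\Lambda$$
is zero. Put $D'=\sum_{i\in\Sigma}s_i(X)$, and consider the triangle (2) for $D'$, with boundary maps $\partial_i'$. The vanishing just proved gives a morphism
$$\rho\colon R\pi_*\mathcal O_{\mathcal C}(-D')[1]\to(\mathcal O_X)_\Lambda\quad\text{with}\quad\rho\,\partial'_i=a_i\ \text{ for all }i\in\Sigma.$$

Let $\mathcal I\subset\mathcal O_{\mathbb P}$ be the ideal of the union of the sections $0$ and $\infty$. Then $\mathcal I\cong\omega_{\mathbb P/X}$. The triangle (2) for these two sections is
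$$\mathcal O_X\xrightarrow{(1,1)}\mathcal O_X\oplus\mathcal O_X\xrightarrow{(\delta_0,\delta_\infty)}Rq_*\mathcal I[1]\xrightarrow{+1},$$
so $\delta_0$ is an isomorphism.

Since $g$ maps $D'$ into the union of $0$ and $\infty$, there is a natural map $g^*\mathcal I\to\mathcal O_{\mathcal C}(-D')$. Pullback of functions thus factors as
$$\mathcal I\xrightarrow{\ u\ }\mathcal I\otimes Rg_*\mathcal O_{\mathcal C}=Rg_*g^*\mathcal I\xrightarrow{\ v\ }Rg_*\mathcal O_{\mathcal C}(-D').$$
Write $\bar u=Rq_*(u)[1]$ and $\bar v=Rq_*(v)[1]$. Naturality of boundary maps gives $\bar v\,\bar u\,\delta_0=\sum_{i\in\Sigma_0}\partial_i'$. By (3),
$$\rho\,\bar v\,\bar u\,\delta_0=\sum_{i\in\Sigma_0}a_i=1.\tag{4}$$

**Step 4: duality on $\mathbb P^1$.** Use $\delta_0$ to identify $Rq_*\mathcal I_\Lambda[1]$ with $(\mathcal O_X)_\Lambda$. By the surjectivity of (1), there is a morphism
$$\psi\colon\mathcal I\otimes Rg_*\mathcal O_{\mathcal C}\to\mathcal I_\Lambda\quad\text{with}\quad Rq_*(\psi)[1]=\rho\,\bar v.$$
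By (4), the morphism $\psi u$ and the canonical morphism $\mathcal I\to\mathcal I_\Lambda$ have the same pushforward. By the injectivity of (1), they are equal. Tensoring with $\mathcal I^{-1}$ gives the required factorization. $\square$

## 4. Proof of Theorem B

Fix $\Lambda$. Call a flat map $A\to B$ of Noetherian rings *good* if, for every cover $Y$ of $B$, there are a cover $X$ of $A$ and a unital morphism $R\Gamma(Y)\to R\Gamma(X_B)_\Lambda$ in $D(B)$. If $X$ works for $Y$, then so does every cover of $A$ that maps to $X$.

**Lemma 4.1.** *A composite of good maps is good.*

*Proof.* Let $A\to B$ and $B\to B'$ be good, and let $Z$ be a cover of $B'$. Choose a cover $Y$ of $B$ that works for $Z$, and a cover $X$ of $A$ that works for $Y$. Flat base change and the multiplication $\Lambda\otimes^L_{\mathbb Z}\Lambda\to\Lambda$ give unital morphisms
$$R\Gamma(Z)\to R\Gamma(Y_{B'})_\Lambda\to\big(R\Gamma(X_{B'})_\Lambda\big)_\Lambda\to R\Gamma(X_{B'})_\Lambda.\qquad\square$$

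**Lemma 4.2.** *Suppose that $b_1,\dots,b_n$ generate the unit ideal of $B$ and that each $A\to B_{b_j}$ is good. Then $A\to B$ is good.*

*Proof.* Given $Y$, choose covers $X_j$ of $A$ that work over $B_{b_j}$. Put $X=X_1\times_A\dots\times_AX_n$ and $M=R\Gamma(X_B)_\Lambda$. We must show that $1$ lies in the image of the $B$-linear map
$$\mathrm{ev}_1\colon\operatorname{Hom}_{D(B)}(R\Gamma(Y),M)\to H^0(M).$$
By (F1), this can be checked after inverting each $b_j$, where it holds by construction. $\square$

**Lemma 4.3.** *Standard étale maps are good.*

*Proof.* Let $B=(A[t]/(h))_b$, where $h$ is monic, $b\in A[t]$, and $h'$ is invertible in $B$. Choose a finite faithfully flat $A$-algebra $A'$ over which $h=\prod_{j=1}^n(t-\alpha_j)$.

For $j\ne k$, the ideal $(t-\alpha_j,t-\alpha_k)$ contains $h'$, so it is the unit ideal in $B\otimes_AA'$. By the Chinese remainder theorem,
$$\operatorname{Spec}(B\otimes_AA')=\coprod_jU_j,\qquad U_j=\operatorname{Spec}A'[1/b(\alpha_j)].$$
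A cover $Y$ of $B$ pulls back to covers $Y_j\to U_j$. By (F2), extend each $Y_j$ to a cover $\overline Y_j$ of $A'$. Put $X=\overline Y_1\times_{A'}\dots\times_{A'}\overline Y_n$. This is a cover of $A$, and there is a $B$-morphism
$$X_B=\coprod_jX|_{U_j}\longrightarrow\coprod_jY_j\longrightarrow Y.$$
Pullback along it is unital. $\square$

The next lemma adapts the argument of [L2, §4]. The transition maps need not be flat.

**Lemma 4.4.** *Let $A\to B$ be a filtered colimit of good maps $A_i\to B_i$. If $A$ and $B$ are Noetherian, then $A\to B$ is good.*

*Proof.* The map $A\to B$ is flat. A cover $Y$ of $B$ descends to a cover $Y_{i_0}$ of some $B_{i_0}$ [St, 01ZM, 081F, 07RR]. For $i\ge i_0$, let $Y_i$ be its base change to $B_i$. A finite affine open covering of $Y_{i_0}$ gives alternating Čech complexes $\check C_i$ and $\check C=\varinjlim\check C_i$. They compute $R\Gamma(Y_i)$ and $R\Gamma(Y)$.

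Choose a quasi-isomorphism $F\to\check C$, where $F$ is a bounded above complex of finite free $B$-modules. Choose a cocycle $e\in F^0$ that maps to $1\in\check C^0$. Let $G\subseteq F$ be the subcomplex formed by the terms of degree $\ge-2$. Then $G$ is a bounded complex of finite free modules, and
$$\tau^{\ge-1}G=\tau^{\ge-1}F\simeq R\Gamma(Y).\tag{5}$$

The data $(G,\ G\to\check C,\ e)$ consist of finitely many elements of $B$ and $\check C$ satisfying finitely many equations. For some $i$, they therefore descend to a bounded complex $G_i$ of finite free $B_i$-modules, a map $G_i\to\check C_i$, and a cocycle $e_i$ mapping to $1$.

Choose a cover $X_i$ of $A_i$ that works for $Y_i$, and let $X$ be its base change to $A$. In $D(B_i)$, the composite
$$G_i\to R\Gamma(Y_i)\to R\Gamma\big((X_i)_{B_i}\big)_\Lambda\to R\Gamma(X_B)_\Lambda$$
sends the class of $e_i$ to $1$. By adjunction, it gives a morphism
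$$G=G_i\otimes^L_{B_i}B\to R\Gamma(X_B)_\Lambda$$
in $D(B)$ that sends the class of $e$ to $1$. The target lies in $D^{\ge-1}(B)$, so this morphism factors through $\tau^{\ge-1}G$. By (5), we obtain a unital morphism $R\Gamma(Y)\to R\Gamma(X_B)_\Lambda$. $\square$

**Lemma 4.5.** *For every Noetherian ring $A$, the map $A\to A[x]$ is good.*

*Proof.* By Lemma 4.4, we may assume that $A$ is of finite type over $\mathbb Z$. Let $Y$ be a cover of $A[x]$. Suppose that, for each minimal prime $\mathfrak p$ of $A$, a cover $X_{\mathfrak p}$ of $A/\mathfrak p$ works for $Y\times_A\operatorname{Spec}(A/\mathfrak p)$. Then $\coprod X_{\mathfrak p}$ works for $Y$. So we may also assume that $A$ is a domain.

Extend $Y$ to a cover $\overline Y$ of $\mathbb P^1_A$ by (F2), and apply Proposition 3.2. Restrict the resulting factorization to $\mathbb A^1_X=X_{A[x]}$ and take derived global sections. Since $g^{-1}(\mathbb A^1_X)$ maps to $Y$, we get unital morphisms
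$$R\Gamma(Y)\to R\Gamma\big(g^{-1}(\mathbb A^1_X)\big)\to R\Gamma(\mathbb A^1_X)_\Lambda$$
in $D(A[x])$. $\square$

*Proof of Theorem B.* By Lemmas 4.5 and 4.1, polynomial extensions are good. By (F5) and Lemmas 4.1–4.3, smooth maps are good. By Popescu's theorem and Lemma 4.4, regular maps are good. $\square$

## 5. Derived splinters and trace ideals

For a cover $Y$ of a Noetherian ring $B$, choose a distinguished triangle
$$F\xrightarrow{\ o\ }B\to R\Gamma(Y)\xrightarrow{+1},$$
and put $H=\operatorname{Hom}_{D(B)}(F,B)$. This is a finite $B$-module, and $\mathfrak t(Y/B)$ is the annihilator of $o\in H$.

Let $a\in B$, and suppose that some morphism $R\Gamma(Y)\to B_\Lambda$ sends $1$ to $a$. Then $ao$ maps to zero in $\operatorname{Hom}_{D(B)}(F,B_\Lambda)$. Consequently,
$$ao\in NH\ \text{ if }\Lambda=\mathbb Z/N,\qquad ao\text{ is }\mathbb Z\text{-torsion if }\Lambda=\mathbb Q.\tag{6}$$
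The first assertion follows from the triangle $B\xrightarrow{N}B\to B_\Lambda$. The second follows from (F1).

*Proof of Theorem C and Theorem A(2).* Let $a\in\mathfrak t(A)$, and let $Y$ be a cover of $B$. For each $\Lambda$, choose $X$ as in Theorem B, and choose a morphism $R\Gamma(X)\to A$ sending $1$ to $a$. The composite
$$R\Gamma(Y)\to R\Gamma(X_B)_\Lambda=\big(R\Gamma(X)\otimes_AB\big)_\Lambda\to B_\Lambda$$
sends $1$ to $a$. By (6), the element $ao$ is $\mathbb Z$-torsion and lies in $NH$ for every $N\ge2$.

The $\mathbb Z$-torsion submodule of $H$ is finitely generated over $B$, so some integer $N\ge2$ kills it. For this $N$, write $ao=Nh$ with $h\in H$. Then $h$ is also $\mathbb Z$-torsion, so $ao=Nh=0$. Thus $a\in\mathfrak t(Y/B)$. This proves $\mathfrak t(A)B\subseteq\mathfrak t(B)$. Taking $a=1$ proves Theorem A(2).

For the reverse inclusion, (F1) gives
$$\mathfrak t(B)\subseteq\bigcap_X\mathfrak t(X_B/B)=\bigcap_X\mathfrak t(X/A)B.$$
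If $B$ is a polynomial ring, it is a free $A$-module, so the last intersection is $\mathfrak t(A)B$.

Suppose instead that $(A,\mathfrak m)$ is complete and the map is local. The ideals $\mathfrak t(X/A)$ form a downward directed family, as one sees by taking fibre products of covers. By Chevalley's lemma, for each $n$ one of them lies in $\mathfrak t(A)+\mathfrak m^n$. Krull's intersection theorem now gives
$$\mathfrak t(B)\subseteq\bigcap_n\big(\mathfrak t(A)B+\mathfrak m^nB\big)=\mathfrak t(A)B.\qquad\square$$

**Remark 5.1 (the direct summand theorem).** The ring $\mathbb Z$ is a derived splinter, because every cover of it contains a finite flat multisection. If $B$ is an unramified regular local ring of mixed characteristic, then $\mathbb Z\to B$ is regular. Hence $B$ is a derived splinter by Theorem A(2). Hochster [Ho, Theorem 6.1] reduced the direct summand conjecture to the unramified case. Sections 2–5 therefore give a new proof of André's theorem, and they use neither perfectoid rings nor almost mathematics.

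## 6. Splinters and plus closure

To replace proper covers of the base by finite ones, we use the following known result.

**(F6)** Let $X$ be proper over a Noetherian ring $A$, and let $p$ be a prime.

- If $p=0$ in $A$, there is a finite cover $X'\to X$ such that $H^i(X,\mathcal O_X)\to H^i(X',\mathcal O_{X'})$ is zero for all $i>0$ (Bhatt [B1, Theorem 1.5]).
- If $A$ and $X$ are $p$-torsion-free, there is a finite cover $X'\to X$ such that $R\Gamma(X,\mathcal O_X/p)\to R\Gamma(X',\mathcal O_{X'}/p)$ factors through the natural map from $H^0(X',\mathcal O_{X'})/p$ (Bhatt–Lurie; see [B4, Theorem 1.11]).

**Proposition 6.1.** *Let $A\to B$ be a regular homomorphism of Noetherian rings, with $A$ a domain. Let $\operatorname{Spec}T$ be a finite cover of $B$, and let $N\ge2$. Then there is a $B$-linear map*
$$T\to(A^+\otimes_AB)/(N)$$
*that sends $1$ to $1$.*

*Proof.* Apply Theorem B to $Y=\operatorname{Spec}T$ and $\Lambda=\mathbb Z/N$, obtaining a cover $X$ of $A$. Replace $X$ by the reduced closure of a closed point of its generic fibre. Then $X$ is integral and generically finite over $A$.

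Let $X^+$ be the normalization of $X$ in an algebraic closure of its function field. It is the inverse limit of integral finite covers of $X$, and $H^0(X^+,\mathcal O)=A^+$. Apply (F6) to each of these covers and pass to the limit.

- If $A$ has positive characteristic, we get $R\Gamma(X^+)=A^+$.
- If $A$ has characteristic zero, then for every prime $p$ we get $H^i(X^+,\mathcal O/p)=0$ for $i>0$. Moreover, the injection $A^+/p\to H^0(X^+,\mathcal O/p)$ is surjective.

In either case, every prime acts invertibly on the cone of $A^+\to R\Gamma(X^+)$. Hence $(A^+)_\Lambda\simeq R\Gamma(X^+)_\Lambda$. We obtain unital morphisms
$$T\to\big(R\Gamma(X)\otimes_AB\big)_\Lambda\to\big(R\Gamma(X^+)\otimes_AB\big)_\Lambda\simeq(A^+\otimes_AB)_\Lambda.$$
Taking $H^0$ finishes the proof. $\square$

*Proof of Theorem A(1).* A Noetherian ring is a splinter if and only if all its local rings are, and a local splinter is a normal domain [DT, Lemmas 2.1.1 and 2.1.3]. We may therefore assume that $A\to B$ is a local map and that $A$ is a normal domain. Then $B$ is a normal domain, since normality ascends along regular maps.

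If the residue characteristic is zero, then $B$ contains $\mathbb Q$, and the normalized field trace shows that $B$ is a splinter.

Suppose that the residue characteristic is $p>0$. Let $\operatorname{Spec}T$ be a finite cover of $B$, and let $n\ge1$. Proposition 6.1 gives a unital $B$-linear map $T\to(A^+\otimes_AB)/(p^n)$. Since $T$ is a finitely presented $B$-module, this lifts to a unital map $T\to(A'\otimes_AB)/(p^n)$ for some finite $A$-subalgebra $A'\subset A^+$. As $A$ is a splinter, there is an $A$-linear retraction $A'\to A$. Composing, we get a unital $B$-linear map
$$T\to B/p^nB.$$

If $p=0$ in $B$, this is the required retraction. Otherwise $p$ is a nonzerodivisor, so $B/p^nB=B_\Lambda$ for $\Lambda=\mathbb Z/p^n$. Let $o\in H$ be the class of Section 5 for $Y=\operatorname{Spec}T$. By (6), we have $o\in p^nH$ for all $n$. Since $H$ is finite and $p\in\mathfrak m_B$, Krull's intersection theorem gives $o=0$. Thus $B\to T$ splits. $\square$

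*Proof of Theorem D.* The flat map of domains $A\to B$ is injective, so it extends to $A^+\to B^+$. The resulting $B$-algebra map $A^+\otimes_AB\to B^+$ gives $J(A^+\otimes_AB)\cap B\subseteq J^+$.

Conversely, let $b\in J^+$. Then $b\in JT$ for some finite $B$-subalgebra $T\subset B^+$. Choose an integer $N\ge2$ whose image lies in $J$. The map of Proposition 6.1 sends $b$ to $b$ and sends $JT$ into the ideal generated by $J$. Hence $b\in J(A^+\otimes_AB)$.

Finally, $I^+$ is the kernel of $A\to A^+/IA^+$. By flatness, $I^+B$ is the kernel of $B\to(A^+\otimes_AB)/I(A^+\otimes_AB)$. By the first assertion, this kernel is $(IB)^+$. $\square$
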